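\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SW}{SW}

\begin{document}

\title{Symplectic Horn inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Lagrangian pinwheels embed into the blow-ups of $\C^2$ and of irrational ruled surfaces. The answer is given by the rigid solutions of Horn's eigenvalue problem, additive in the first case and multiplicative in the second.
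\end{abstract}

\maketitle

\section{Statement of the main result}

Which rational homology balls $B_{p,q}$ embed into a given symplectic $4$-manifold, and how does the answer depend on the symplectic form? We settle this question for all blow-ups of $\C^2$ and all blow-ups of irrational ruled surfaces.

Let $0<q<p$ be coprime, and let $B_{p,q}$ be the Milnor fibre of the $\Q$-Gorenstein smoothing of the Wahl singularity $\frac1{p^2}(1,pq-1)$. It retracts onto a Lagrangian skeleton, a disc whose boundary is wrapped $p$ times around a circle. A \emph{$(p,q)$-pinwheel} $L\subset X$ is the image of this skeleton under a symplectic embedding of one of its neighbourhoods. An orientation of the disc gives a class $[L]\in H_2(X;\Z/p)$. The types $(p,q)$ and $(p,p-q)$ coincide, and a $(2,1)$-pinwheel is a Lagrangian $\R P^2$.

Call a family of $p\times p$ matrices \emph{irreducible} if its only common invariant subspaces are $0$ and $\C^p$.

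\begin{thm}\label{thm:add}
Let $X$ be the blow-up of $\C^2$ along $n$ disjoint balls, with exceptional classes $E_i$ of areas $\mu_i$. Let $0\le d_i<p$. The class $\sum d_iE_i$ contains a $(p,q)$-pinwheel if and only if $\sum d_i\equiv\pm q \pmod p$,
\begin{equation}\label{eq:rigid}
\textstyle\sum_i d_i(p-d_i)=p^2-1,
\end{equation}
and there is an irreducible family of orthogonal projections $P_i$ of $\C^p$, of ranks $d_i$, such that
\[
\mu_1P_1+\dots+\mu_nP_n\quad\text{is a scalar matrix.}
\]
\end{thm}

For $p=2$, exactly three of the $d_i$ are non-zero. The traceless parts of the three matrices $\mu_iP_i$ are then the sides of a non-degenerate triangle in $\R^3$, and we obtain the triangle inequality of Shevchishin and Smirnov \cite{SS}. More generally, the class $E_1+\dots+E_{p+1}$ contains a $(p,1)$-pinwheel exactly when $p\mu_i<\mu_1+\dots+\mu_{p+1}$ for all $i\le p+1$.

\begin{thm}\label{thm:mult}
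Let $(X,\omega)$ be an $n$-fold symplectic blow-up of a ruled surface of genus $g\ge1$. Suppose that the fibre class $F$ has area $1$ and the exceptional classes $E_i$ have areas $\mu_i$. The class of any $(p,q)$-pinwheel is the reduction of some $c=kF+\sum d_iE_i$ with $0\le d_i<p$. Such a class contains a $(p,q)$-pinwheel if and only if $2k+\sum d_i\equiv\pm q\pmod p$, equation \eqref{eq:rigid} holds, and there is an irreducible family $U_1,\dots,U_n\in U(p)$ with
\[
U_1U_2\cdots U_n=\exp\big(2\pi\sqrt{-1}\,\omega(c)/p\big)\cdot\mathrm{Id},
\]
where $U_i$ has eigenvalues $\exp(2\pi\sqrt{-1}\,\mu_i)$ and $1$, with multiplicities $d_i$ and $p-d_i$.
\end{thm}

The additive obstruction also holds in manifolds whose symplectic forms are not classified.

\begin{thm}\label{thm:asph}
Let $M$ be a closed aspherical symplectic $4$-manifold with $b^+>1$, and let $X$ be any blow-up of $M$, with exceptional classes $E_i$ of areas $\mu_i$. Every $(p,q)$-pinwheel in $X$ lies in a class $\sum d_iE_i$ satisfying the conditions of Theorem \ref{thm:add}. Conversely, if these conditions hold and $t>0$ is small, then some blow-up of $M$ of sizes $t\mu_i$ contains such a pinwheel.
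\end{thm}

The two matrix problems are cases of Horn's problem \cite{Fu} and of its multiplicative version \cite{AW,Be}, and \eqref{eq:rigid} is Katz's rigidity condition \cite{Ka}. Our proof produces the relevant Horn inequalities geometrically: each says that an exceptional sphere in the rational blow-up of $L$ has positive area.

Evans and Smith \cite{ES} showed that the pinwheels in $\C P^2$ are governed by the Markov equation. The dependence on the symplectic form was found for $\R P^2$ in \cite{SS}, following the construction in \cite{BLW}. Evans asked about the $(3,1)$-pinwheel in $S^2\times S^2$ \cite[Problem J.7]{Ev}, and Adaloglou \cite{Ad} answered this. Adaloglou and Hauber \cite{AH} treated certain $(p,1)$-pinwheels in the two rational ruled surfaces.

Our method is that of \cite{SS}: blow up the Lagrangian rationally, compare the homology lattices, and use the positivity of areas. The link between Wahl singularities and exceptional bundles is due to Hacking \cite{Ha}. Markings of Wahl chains were introduced by Urz\'ua and Z\'u\~niga \cite{UZ} for del Pezzo surfaces. The numerical arguments of \S\ref{ss:par} are modelled on Perling's work \cite{Pe}, and the description of stability by perpendicular objects comes from quiver theory \cite{DW}.

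We do not treat closed rational surfaces. For blow-ups of a ball of fixed size, the conditions of Theorem \ref{thm:add} are necessary, but we prove them sufficient only when the ball is large.

\section{Preliminaries}

\subsection{Symplectic rational blow-up}
Expand $p^2/(pq-1)$ as a Hirzebruch--Jung continued fraction $[b_1,\dots,b_\ell]$ with $b_j\ge2$. A \emph{Wahl chain} $D=D_1+\dots+D_\ell$ is a linear chain of spheres with $D_j^2=-b_j$, in which consecutive spheres meet once, transversally and positively.

A neighbourhood of a symplectic Wahl chain in $(\wt X,\wt\omega)$ can be replaced by a neighbourhood $B\cong B_{p,q}$ of a pinwheel $L$, giving a symplectic manifold $(X,\omega)$ \cite{Sy}. Every pinwheel arises in this way \cite{Kh,AH}, and $\wt X$ is called its \emph{rational blow-up}. The two forms agree outside the exchanged pieces. The numbers $b_1$ and $b^+$ do not change, $b^-(\wt X)=b^-(X)+\ell$, and the canonical classes satisfy $\wt K^2=K^2-\ell$.

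A map to an aspherical manifold is null-homotopic on both exchanged pieces, because their fundamental groups are finite. Such a map $f$ can therefore be made constant on one piece and transferred between $X$ and $\wt X$. We keep the letter $f$ on both sides.

We use three known facts about closed symplectic $4$-manifolds.
\begin{itemize}
\item[(R1)] A minimal manifold which is neither rational nor ruled has $K^2\ge0$ and $K\cdot[\omega]\ge0$ \cite{Liu}.
\item[(R2)] In a blown-up ruled surface of genus $g\ge1$, the exceptional classes are the $E_i$ and the $F-E_i$. Every class of positive square which is positive on these and on $F$ contains a symplectic form deformation equivalent to the given one. The manifold, together with the classes $F,E_i$, is determined up to symplectomorphism by $g$, the topological type of the sphere bundle, the areas of $F,E_i$, and the volume \cite{LM,Mc2,LL}.
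\item[(R3)] Let $b^+=1$, and let a configuration of $\omega$-symplectic surfaces with positive transverse intersections be given. If $\omega'$ is deformation equivalent to $\omega$ and its class is positive on each of the surfaces, then there is an $\omega'$-symplectic configuration with the same classes and the same intersection pattern \cite{DLW}.
\end{itemize}

\begin{lem}\label{lem:ruled}
If one of $X,\wt X$ is a blown-up ruled surface of genus $g\ge1$, then so is the other, with the same fibre class.
\end{lem}

\begin{proof}
Transfer the ruling $f$ to the other manifold. There the class $F=f^*[\mathrm{pt}]$ still has square $0$, positive area, and $K\cdot F=-2$. It vanishes on spheres, so it comes from the minimal model. When $b^+=1$, two classes of non-negative square and non-negative area have non-negative product. Hence (R1) shows that the minimal model is rational or ruled, and it is ruled of genus $g$ because $b_1=2g$. Its fibre class has square $0$ and is orthogonal to $F$, so it is a multiple of $F$. Pairing with $K$ shows that it equals $F$.
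\end{proof}

\subsection{Lattice calculation}
The Wahl singularity is the toric surface defined by the positive quadrant and the lattice
\[
\cN=\{(\alpha,\beta)\in\Z^2:\ \beta\equiv(pq-1)\alpha \bmod p^2\}.
\]
The rays $v_j=(\alpha_j,\beta_j)$ of its minimal resolution satisfy
\[
v_0=(0,p^2),\quad v_{\ell+1}=(p^2,0),\quad \alpha_1=\beta_\ell=1,\quad v_{j-1}+v_{j+1}=b_jv_j .
\]
It follows that the inverse of the intersection matrix of $D$ has entries $-\alpha_i\beta_j/p^2$ for $i\le j$. The same formula holds for the chain given by any finer regular subdivision of the quadrant.

For $x\in H_2(\wt X)$ put $x_j=x\cdot D_j$, and let $\bar x$ be the orthogonal projection of $x$ to $D^\perp\subset H_2(\wt X;\Q)$. By adjunction, $\wt K+\sum_j(1-(\alpha_j+\beta_j)/p^2)D_j$ lies in $D^\perp$. Therefore
\begin{equation}\label{eq:proj}
\begin{gathered}
\bar x\cdot\bar y=x\cdot y+\sum_{i,j}x_iy_j\frac{\alpha_{\min(i,j)}\beta_{\max(i,j)}}{p^2},\\
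\wt K\cdot\bar x=\wt K\cdot x+\sum_jx_j\Big(1-\frac{\alpha_j+\beta_j}{p^2}\Big),\qquad
\wt\omega(\bar x)=\wt\omega(x)+\sum_j\varepsilon_jx_j,
\end{gathered}
\end{equation}
with constants $\varepsilon_j>0$. The homomorphism $\lambda(x)=\sum\alpha_jx_j\in\Z/p^2$ vanishes on every $D_j$. It is the boundary map to $H_1(\partial B)\cong\Z/p^2$. Since $v_j\in\cN$, we get
\begin{equation}\label{eq:cong}
\bar x\cdot\bar y\equiv\frac{(pq-1)\lambda(x)\lambda(y)}{p^2},\qquad
\wt K\cdot\bar x\equiv-\frac{q\,\lambda(x)}{p}\pmod 1 .
\end{equation}

Excision identifies $H_2(X,L)$ with $H_2(\wt X)/\langle D_j\rangle$. Since $H_2(L)=0$ and $H_1(L)=\Z/p$, the group $H_2(X)$ is the kernel of $\lambda \bmod p$ on this quotient. A non-zero multiple of any class is carried by the common part of $X$ and $\wt X$. So \eqref{eq:proj} computes the intersection form, $K$ and $\omega$ on $H_2(X)$.

Suppose that $\nu\in H_2(X,L)$ has $\lambda(\nu)\equiv1\pmod p$. Its boundary is $u$ times the core circle of $L$, where $u$ is prime to $p$. Subtracting $u$ times the disc of $L$ from $p\nu$ gives a cycle, so $p\nu\equiv-u[L]\pmod p$. Now $K\cdot p\nu\equiv-q$ by \eqref{eq:cong}, and $K\cdot[L]\equiv\pm q$ by \cite[Lemma 2.13]{ES}. Hence $u\equiv\pm1$. We have proved the following.

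\begin{lem}\label{lem:lattice}
The group $H_2(X)$ is the kernel of $\lambda\bmod p$ on $H_2(\wt X)/\langle D_j\rangle$. Its intersection form, canonical class and symplectic class are given by \eqref{eq:proj}. If $\lambda(\nu)\equiv1\pmod p$, then $p\nu$ reduces to $\pm[L]$ modulo $p$. \qed
\end{lem}

\subsection{Parabolic bundles}\label{ss:par}
Let $V$ be the lattice with orthogonal basis $F,E_1,\dots,E_n$, where $F^2=0$ and $E_i^2=-1$. Put $K\cdot F=-2$, $K\cdot E_i=-1$, $\omega(F)=1$ and $\omega(E_i)=\mu_i\in(0,1)$.

Fix $n$ points of $\mathbb P^1$. A \emph{parabolic bundle} is a vector bundle on $\mathbb P^1$, say of rank $r$ and degree $k$, with a subspace of dimension $d_i$ in its fibre over the $i$-th point. We give it the class
\[
x=(r,c)\in\cK:=\Z\oplus V,\qquad c=kF+\textstyle\sum d_iE_i,
\]
and we write $\deg x=-K\cdot c=2k+\sum d_i$.

Parabolic bundles are the vector bundles on the weighted projective line of weights $(2,\dots,2)$. We need the following facts about coherent sheaves on this line \cite{GL,Le,Me}. The Grothendieck group is $\cK$, and $\Ext^2$ vanishes identically. Every sheaf is the sum of a bundle and a torsion sheaf. The simple torsion sheaves have the classes $(0,E_i)$, $(0,F-E_i)$ and $o=(0,F)$. Every exceptional object of the derived category is a shifted sheaf. Every exceptional sheaf belongs to an exceptional collection of length $n+2$. The Euler form is
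\[
\chi(x,x')=rr'+rk'-r'k-\textstyle\sum d_i(r'-d_i').
\]
In particular $\chi(x,o)=-\chi(o,x)=r$, and $\chi(x,x')=-c\cdot c'$ when $r=r'=0$. With $h=c-\frac r2\sum E_i$ we have
\begin{equation}\label{eq:euler}
\begin{aligned}
\chi(x,x')+\chi(x',x)&=2(1-\tfrac n4)rr'-2h\cdot h',\\
\chi(x,x')-\chi(x',x)&=r\deg x'-r'\deg x .
\end{aligned}
\end{equation}

A parabolic bundle is \emph{stable} if every non-zero subsheaf of smaller rank has smaller slope $\omega(c)/r$. Since $\omega$ is positive on non-zero torsion sheaves, the same inequality then holds for all non-zero proper subsheaves. For $r=p$, equation \eqref{eq:rigid} says that $\chi(x,x)=1$. A stable bundle is simple, so it is exceptional if it satisfies this equation. Stability is related to our matrix problems by two classical theorems.
\begin{itemize}
\item[(S1)] A stable bundle of class $(p,c)$ exists if and only if there is an irreducible family $U_i$ as in Theorem \ref{thm:mult} \cite{MS,Bi}. (One adds a point with scalar monodromy to make the parabolic degree zero.)
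\item[(S2)] A bundle of class $(p,\sum d_iE_i)$ which is stable for the weights $\mu_i/T$, for all large $T$, exists if and only if there is an irreducible family $P_i$ as in Theorem \ref{thm:add}.
\end{itemize}
To see (S2), note that for large $T$ stability means that the underlying bundle is trivial and that its subspaces $W_i\subset\C^p$ satisfy $\sum\mu_i\dim(W\cap W_i)/\dim W<\sum\mu_id_i/p$ for all $0\ne W\subsetneq\C^p$. By King's theorem \cite{Ki}, this holds if and only if the projections to the $W_i$, for some Hermitian metric, form such a family.

A sequence $x_1,\dots,x_{n+2}$ in $\cK$ is an \emph{exceptional basis} if $\chi(x_i,x_i)=1$ and $\chi(x_j,x_i)=0$ for $j>i$. It is a basis because its Gram determinant is $1$. A \emph{mutation} replaces an adjacent pair $(x,y)$ by $(y-\chi(x,y)x,\,x)$ or by $(y,\,x-\chi(x,y)y)$. We also allow changes of sign. These operations are invertible, and they lift to exceptional collections in the derived category.

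Let $x$ precede $y$ in an exceptional basis, with ranks $r,r'>0$, and put $\xi=c(y)/r'-c(x)/r$. The two lines of \eqref{eq:euler} give
\begin{equation}\label{eq:pair}
\chi(x,y)=rr'\big(\xi^2+r^{-2}+r'^{-2}\big)=-rr'\,K\cdot\xi .
\end{equation}

\begin{lem}\label{lem:reduce}
Suppose that $x,y$ as above are adjacent and $\chi(x,y)>0$. Then either a mutation lowers the sum of the absolute values of the ranks, or $r=1$ and $y=x+o$.
\end{lem}

\begin{proof}
Put $\delta=\chi(x,y)$, and suppose that $r\le r'$; the other case is symmetric. Since $\xi^2\le0$, formula \eqref{eq:pair} gives $-r'<\delta r-r'\le r^2/r'\le r'$. So replacing $y$ by $y-\delta x$ lowers the sum, unless $r=r'$ and $\xi^2=0$. In that case $\delta=2$ and $y-x=t\,o$ with $t\in\Z$. Then $1=\chi(x,y-x)=rt$.
\end{proof}

\begin{lem}\label{lem:realise}
Every exceptional basis consists of the classes of an exceptional collection. For each of its members $x$, the rank and $\deg x$ are coprime.
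\end{lem}

\begin{proof}
By \eqref{eq:euler}, a mutation changes the vector $(r,\deg x)$ by an element of $SL_2(\Z)$. So both assertions are invariant under mutations, and we may assume that the ranks are non-negative with the least possible sum. Moving a member of rank zero to the right, while mutating the members that it passes, changes no ranks. Thus we may take the basis to be $x_1,\dots,x_m,y_1,\dots,y_t$, where $x_i$ has rank $r_i>0$ and $y_j$ has rank $0$.

Put $A_i=c(x_{i+1})/r_{i+1}-c(x_i)/r_i$. The $A_i$ and the $c(y_j)$ form a basis of $V\otimes\Q$. Each $c(y_j)$ has square $-1$ and is orthogonal to the other vectors of this basis. Hence $F=\sum z_iA_i$ with $z_i\in\Q$. By \eqref{eq:pair}, the vector $\xi=A_i+\dots+A_{j-1}$ satisfies $\xi^2+K\cdot\xi=-r_i^{-2}-r_j^{-2}$. Comparing these equations for different $i,j$ gives
\[
A_{i-1}\cdot A_i=r_i^{-2},\qquad A_i\cdot A_j=0\ \ (|i-j|>1),\qquad K\cdot A_i\le-A_i\cdot\textstyle\sum_jA_j .
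\]
Therefore $F'=\sum|z_i|A_i$ has $F'^2\ge F^2=0$, so it is a non-zero multiple of $F$. Moreover $K\cdot F'\le0$, and hence $K\cdot F'<0$. Thus $K\cdot A_i<0$ for some $i$. By \eqref{eq:pair} and Lemma \ref{lem:reduce}, the class $x=x_i$ has rank $1$ and $x_{i+1}=x+o$.

The equation $\chi(x,x)=1$ says that all coefficients $d_j$ of $x$ are $0$ or $1$. So $x$ is the class of a parabolic line bundle $\mathcal L$. Move the pair $(x,x+o)$ to the front, mutating the other members. Every other member $z$ now satisfies $\chi(z,o)=\chi(z,x)=0$ and $\chi(z,z)=1$. This gives $z=\pm(0,E_j)$ with $d_j=1$, or $z=\pm(0,F-E_j)$ with $d_j=0$. Up to signs, the basis thus consists of the classes of $\mathcal L$, $\mathcal L(1)$, and one simple torsion sheaf at each marked point. There is no non-zero morphism from a later one of these sheaves to an earlier one, and the Euler form then shows that they form an exceptional collection.
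\end{proof}

\section{The inequalities}

\subsection{Marked chains and stable bundles}
A \emph{marking} of a Wahl chain is a combinatorial datum. It consists of $n+1$ disjoint $(-1)$-spheres $\wt C_0,\dots,\wt C_n$, the \emph{leaves}, each meeting the chain once, such that the intersection matrix of the whole configuration is negative semidefinite and degenerate.

Contracting the leaves gives a chain which is again negative semidefinite and degenerate. Such a chain is a single $0$-curve or contains a $(-1)$-curve, so it contracts to a $0$-curve. It is therefore a fibre of a toric ruled surface. Likewise, the marked chain can be obtained by blowing up a fibre of any ruled surface.

Number the leaves in their order along the chain. From now on, $(\alpha_a,\beta_a)$ denotes the ray of the component met by $\wt C_a$. The projections $C_a$ of the leaves to $D^\perp$ form a basis of a lattice $V^+$, and by \eqref{eq:proj}
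\begin{equation}\label{eq:leaves}
C_a\cdot C_b=\frac{\alpha_a\beta_b}{p^2}-\delta_{ab}\ \ (a\le b),\qquad
K\cdot C_a=-\frac{\alpha_a+\beta_a}{p^2},\qquad \lambda(C_a)=\alpha_a .
\end{equation}
We say that the marking \emph{represents} $c\in V$ if the kernel of $\lambda\bmod p$ on $V^+$ is identified with $V$, preserving the form and $K$, and $c=p\nu$ for some $\nu\in V^+$ with $\lambda(\nu)\equiv1\pmod p$. The class of the fibre is then $F$, since it has square $0$ and pairs to $-2$ with $K$. Thus
\begin{equation}\label{eq:fibre}
F=\textstyle\sum m_aC_a,
\end{equation}
where $m_a>0$ is the multiplicity of $\wt C_a$ in the fibre. The inequalities of the title are
\begin{equation}\label{eq:horn}
\omega(C_a)>0,\qquad a=0,\dots,n.
\end{equation}

To compare them with stability, fix $e=(p,p\nu)\in\cK$ and put $\eta=\nu-\frac12\sum E_i$. By \eqref{eq:euler}, the condition $\chi(e,e)=1$ is equivalent to
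\begin{equation}\label{eq:eta}
\eta^2=1-n/4-1/p^2 .
\end{equation}
Assume this. Write any $x\in\cK$ as $(\alpha,\alpha\nu-C)$, and define $\beta$ by $K\cdot C=-(\alpha+\beta)/p^2$. Substituting $h=\alpha\eta-C$ in \eqref{eq:euler} gives
\begin{equation}\label{eq:ex}
\chi(e,x)=p\,\eta\cdot C-\frac{\beta-\alpha}{2p},\qquad \chi(x,e)-\chi(e,x)=\frac{\alpha+\beta}{p},
\end{equation}
and then
\begin{equation}\label{eq:key}
\chi(x,x')=\frac{\beta\alpha'}{p^2}-C\cdot C'\qquad\text{whenever }\chi(e,x)=\chi(e,x')=0 .
\end{equation}

Let $(G_0,\dots,G_n,\cE)$ be an exceptional collection with classes $g_a=(\alpha_a,\alpha_a\nu-C_a)$ and $e$. Mutations of its first $n+1$ members produce the \emph{dual collection} $(S_n,\dots,S_0,\cE)$, whose classes satisfy $\chi(g_a,s_b)=\delta_{ab}$. Every exceptional collection of this length ending with $\cE$ is the dual of another one. Pairing with $e$ and the $s_a$ shows that $o=pe-\sum r(s_a)g_a$, that is,
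\begin{equation}\label{eq:ranks}
\textstyle\sum r(s_a)\alpha_a=p^2,\qquad F=\sum r(s_a)C_a .
\end{equation}

\begin{prop}\label{prop:one}
Suppose that a marking represents $c$. Then there is an exceptional parabolic bundle of rank $p$, with class $(p,c')$ and $c'-c\in p\langle E_1,\dots,E_n\rangle$, which is stable whenever \eqref{eq:horn} holds.
\end{prop}

\begin{proof}
Take a toric ruled surface whose invariant fibres are the contracted chain and a smooth fibre, and blow up $n+1$ general points of the chain to create the leaves. Let $\sigma_0$ and $\sigma_\infty$ be the toric sections meeting $D_1$ and $D_\ell$. Then $\wt K=-(\sigma_0+\sigma_\infty+D+F)$ and $\wt K^2=8-n-\ell$. Project to $D^\perp$, keeping the names of the sections. We get $K=-(\sigma_0+\sigma_\infty+F)$ and $K^2=8-n$, and \eqref{eq:proj} gives
\[
\sigma_0\cdot\sigma_\infty=1/p^2,\qquad \sigma_0\cdot C_a=\beta_a/p^2,\qquad \sigma_\infty\cdot C_a=\alpha_a/p^2 .
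\]
The class $\eta_0=(\sigma_0-\sigma_\infty)/2$ is orthogonal to $F$, so it lies in $V\otimes\Q$. It satisfies
\[
\eta_0^2=\tfrac14(K+F)^2-\sigma_0\cdot\sigma_\infty=1-\frac n4-\frac1{p^2},\qquad
\eta_0\cdot C_a=\frac{\beta_a-\alpha_a}{2p^2}.
\]
Since $\lambda(\sigma_0)=1$, the numbers $(\sigma_0-\nu)\cdot E_i$ are integers by \eqref{eq:cong}. Add a combination of the $E_i$ to $\nu$ so that they all equal $1$. As $\eta_0\cdot E_i=\sigma_0\cdot E_i-\frac12$, the class $\eta=\nu-\frac12\sum E_i$ now differs from $\eta_0$ by a multiple of $F$.

Put $e=(p,p\nu)$ and $g_a=(\alpha_a,\alpha_a\nu-C_a)$. These lie in $\cK$ because $\lambda(\nu)\equiv1\pmod p$. By \eqref{eq:eta} and \eqref{eq:ex}, we have $\chi(e,e)=1$ and $\chi(e,g_a)=0$. By \eqref{eq:leaves} and \eqref{eq:key}, we have $\chi(g_b,g_a)=\delta_{ab}$ for $a\le b$. So $(g_0,\dots,g_n,e)$ is an exceptional basis, and Lemma \ref{lem:realise} lifts it to a collection $(G_0,\dots,G_n,\cE)$. Comparing \eqref{eq:fibre} with \eqref{eq:ranks} gives $r(s_a)=m_a>0$. After even shifts, $\cE$ and all the $S_a$ are therefore bundles.

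Consider the linear function $\theta(x)=\omega(c(x))-r(x)\,\omega(\nu)$ on $\cK$. Evaluation on $e$ and the $g_a$ shows that
\[
\theta(x)=-\textstyle\sum_a\omega(C_a)\,\chi(x,s_a).
\]
Let $\cE'\subset\cE$ have rank strictly between $0$ and $p$. Since $\Ext^2=0$, the group $\Ext^1(\cE',S_a)$ is a quotient of $\Ext^1(\cE,S_a)=0$. Hence $\chi(\cE',S_a)\ge0$. These numbers cannot all vanish, because the class of $\cE'$ is not an integer multiple of $e$. So \eqref{eq:horn} implies $\theta(\cE')<0$.
\end{proof}

\begin{prop}\label{prop:two}
Let $\cE$ be an exceptional parabolic bundle of class $e=(p,c)$, with $p\ge2$ and $0<d_i<p$ for all $i$. Let $q$ be the residue of $\deg e$ modulo $p$. Then $q$ is prime to $p$, and the $(p,q)$-chain has a marking representing $c$ for which \eqref{eq:horn} holds whenever $\cE$ is stable.
\end{prop}

\begin{proof}
\emph{Step 1: choice of a collection.} Include $\cE$ in an exceptional collection $(S_n,\dots,S_0,\cE)$. By Lemma \ref{lem:realise}, $p$ and $q$ are coprime. A class $z$ of rank zero with $\chi(z,z)=1$ has the form $(0,kF\pm E_i)$, and then $\chi(e,z)=pk\pm d_i\ne0$. So no $s_a$ has rank zero, and we may choose the collection so that the ranks $m_a=r(s_a)$ are positive with the least possible sum.

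The second alternative of Lemma \ref{lem:reduce} cannot occur among the $s_a$, since $\chi(e,o)\ne0$. Hence $\chi(s_{a+1},s_a)\le0$ for all $a$. By \eqref{eq:pair}, the ratio $\deg/r$ does not increase along $s_n,\dots,s_0$, and therefore $\chi(s_b,s_a)\le0$ for all $b>a$.

Let $(G_0,\dots,G_n,\cE)$ be the collection with this dual. Put $\nu=c/p$, and define $\alpha_a,\beta_a,C_a$ from $g_a$ as above. We have $g_b=\sum_a\chi(g_a,g_b)s_a$. The matrix $\chi(g_a,g_b)$ is the inverse transpose of the unitriangular matrix $\chi(s_a,s_b)$, so its entries are non-negative. Using \eqref{eq:key} and \eqref{eq:ranks} for the second equality below, we find
\[
\alpha_b=\textstyle\sum_a\chi(g_a,g_b)\,m_a>0,\qquad \beta_a=\sum_b\chi(g_a,g_b)\,m_b>0 .
\]
Formula \eqref{eq:key} for $\chi(g_b,g_a)=\delta_{ab}$, $a\le b$, shows that the products $C_a\cdot C_b$ are as in \eqref{eq:leaves}. The same formula for $\chi(g_a,g_b)\ge0$ then shows that $\beta_a/\alpha_a$ does not increase with $a$.

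\emph{Step 2: the marking.} By \eqref{eq:euler} and \eqref{eq:ex}, we have $\beta_a=(p\deg e-1)\alpha_a-p^2\deg g_a$. This formula defines an isomorphism $\Z^2\to\cN$ taking $(\alpha_a,\deg g_a)$ to $(\alpha_a,\beta_a)$. By Lemma \ref{lem:realise}, the vectors $(\alpha_a,\beta_a)$ are primitive in $\cN$.

Take a regular subdivision of the quadrant which contains all these rays and is minimal with this property. Let $\widehat D$ be the corresponding chain, and attach a leaf $\wt C_a$ to the component with ray $(\alpha_a,\beta_a)$. The projections of the leaves to $\widehat D^\perp$ have the Gram matrix \eqref{eq:leaves}, which is that of the basis $C_a$ of $V\otimes\Q$. So the whole configuration is negative semidefinite and degenerate.

Suppose that $\widehat D\neq D$. Then $\widehat D$ contains a $(-1)$-curve, and by minimality this curve carries a leaf. The sum of these two curves has square $0$ and meets a neighbouring component of $\widehat D$ positively. This contradicts semidefiniteness. Hence $\widehat D=D$, and we have a marking.

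The map $(\alpha,v)\mapsto\alpha\nu-v$ takes $\cK$ onto $V+\Z\nu$. Its kernel is $\Z e$, because $K\cdot c$ is prime to $p$. So the $C_a$ form a basis of $V+\Z\nu$. The homomorphism $V+\Z\nu\to\Z/p$ with kernel $V$ and $\nu\mapsto1$ takes $C_a$ to $\alpha_a$, so it is $\lambda\bmod p$. Thus the marking represents $c$.

\emph{Step 3: the inequalities.} The cone $R$ of the canonical map $G_a\to\RHom(G_a,\cE)^*\otimes\cE$ is exceptional, hence a shifted sheaf. We may take $G_a$ to be a bundle, since $\alpha_a>0$. Then $R$ has cohomology only in degrees $-1$ and $0$, and by \eqref{eq:ex} its class has rank $p\chi(g_a,e)-\alpha_a=\beta_a>0$. So the cohomology in degree $-1$ vanishes, and $G_a$ embeds into a direct sum of copies of $\cE$.

It follows that $G_a$ has a filtration whose quotients are subsheaves of $\cE$. At least one of them is non-zero and proper, since $g_a\notin\Z e$. If $\cE$ is stable, we conclude that $-\omega(C_a)=\theta(g_a)<0$, with $\theta$ as in the previous proof.
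\end{proof}

\subsection{Proofs of the theorems}
The conditions in the theorems do not change if we discard an index with $d_i=0$, or replace $d_i=p$ by $d_i=0$. They are also invariant under $c\mapsto p\sum E_i-c$: replace $P_i$ by $\mathrm{Id}-P_i$, and $U_i$ by $\exp(2\pi\sqrt{-1}\,\mu_i)\overline{U}_i$. So we may work with classes up to sign.

\subsubsection{Necessity}
A compact part of a blow-up of $\C^2$ embeds into a blow-up of a large flat torus. It is therefore enough to treat Theorems \ref{thm:mult} and \ref{thm:asph}. Let $L\subset X$ be a $(p,q)$-pinwheel, and let $f$ be the map to the base of the ruling or to $M$. Since $f$ is null-homotopic on $L$, the class $[L]$ is a combination of $F$ and the $E_i$ in the ruled case, and of the $E_i$ in the aspherical case. The congruence for $q$ is the relation $K\cdot[L]\equiv\pm q$.

Let $\wt V\subset H_2(\wt X)$ be the kernel of $f_*$. It contains the classes of all spheres. The map $H_1(L)\to H_1(X)$ is zero and $f_*$ is surjective on $H_2(X)$, so there is $\nu\in\wt V/\langle D_j\rangle$ with $\lambda(\nu)\equiv1\pmod p$. This quotient is torsion-free because $K\cdot p\nu$ is prime to $p$. Hence $\wt V$ is torsion-free too.

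\emph{Step 1: generators of $\wt V$.} In the ruled case, Lemma \ref{lem:ruled} shows that $\wt V$ has an orthogonal basis consisting of $F$ and exceptional classes $\wt E_i$.

In the aspherical case, we claim that $\wt V$ has an orthogonal basis of exceptional classes $\wt E_i$. Write $\SW(A)$ for the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $A$, so that $\SW(A)=\pm\SW(K-A)$. Taubes's theorem and the blow-up formula give $\SW_X(f^*K_M)=\pm\SW_X(\sum E_i)=\pm1$. The spin$^c$ structures defined by $f^*K_M$ on $X$ and $\wt X$ agree on the common part, and both have expected dimension $0$. By the rational blow-down formula \cite{FS,Pa}, their invariants agree up to sign. (That formula uses only that the exchanged pieces are negative definite, have $b_1=0$, and are bounded by a lens space.)

Thus $A=\wt K-f^*K_M$ has $\SW_{\wt X}(A)\ne0$. By \cite{Ta}, $A$ is represented by an embedded symplectic curve whose components of negative square are exceptional spheres. Since $A^2=\wt K^2-K_M^2=-(n+\ell)$, there are at least $n+\ell$ such components. They lie in $\wt V$, which has rank $n+\ell$, and the claim follows.

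\emph{Step 2: the leaves.} Choose a tame almost complex structure $J$ for which $D$ is holomorphic and which is generic away from $D$. Each $\wt E_i$ is represented by a connected union of $J$-spheres. In the ruled case so is $F$, through any given point. Hence $J$-spheres generate $\wt V$.

A simple $J$-sphere not contained in $D$ has $c_1\ge1$ by genericity, and has non-positive square. By adjunction, either it is an embedded $(-1)$-sphere, or its class is a multiple of $F$. In the second case it meets no other $J$-sphere. If two $(-1)$-spheres intersect, their sum is a multiple of $F$, and they meet no third $J$-sphere.

A $(-1)$-sphere $\wt C$ meets $D$ at most once. Otherwise $\Gamma=\wt C+D$ would satisfy $\Gamma^2+\wt K\cdot\Gamma=2\wt C\cdot D-4\ge0$. Write $\Gamma=kF+\sum z_i\wt E_i$, with $k=0$ in the aspherical case. The inequality becomes
\[
k\le-\textstyle\sum z_i(z_i+1)/2\le-\sum\max(z_i,0).
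\]
Each $\wt E_i$ has positive area, which in the ruled case is less than that of $F$. So $\wt\omega(\Gamma)\le0$, a contradiction.

Let $\Theta$ be the union of $D$ and the $(-1)$-spheres meeting it. These spheres are pairwise disjoint, and every other $J$-sphere is disjoint from $\Theta$. The components of $\Theta$ are linearly independent. Indeed, write a relation as $P=Q$, where $P$ and $Q$ are effective with no common component. Then $P^2=P\cdot Q\ge0$, so $P$ and $Q$ are orthogonal to $\wt V$. As $\Theta$ is connected, each of them involves all components or none. So one of them is empty, and positivity of area shows that both are.

A $(-1)$-sphere disjoint from $\Theta$ defines a class in $H_2(X)$ which lies in the kernel of $f_*$, has square $-1$, and pairs to $-1$ with $K$. This class is some $E_i$ or $F-E_i$. In the ruled case, the curve of class $F$ through a point of $D$ lies in $\Theta$. Thus, in both cases, $\wt V$ is the orthogonal sum of the lattice of $\Theta$ and the span of some of the $E_i$. We may take $\nu$ in the first summand and discard these indices, for which $d_i=0$. By \eqref{eq:proj}, the projection of each leaf of $\Theta$ has positive $\omega$-area.

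\emph{Step 3: conclusion.} In the ruled case, $\Theta$ is a marking. By Lemma \ref{lem:lattice}, it represents the class $p\nu\equiv\pm[L]$, and it satisfies \eqref{eq:horn}. Proposition \ref{prop:one} and (S1) give the conditions of Theorem \ref{thm:mult}.

In the aspherical case, the lattice of $\Theta$ is negative definite and unimodular. After contracting the leaves we get a negative definite unimodular chain, and such a chain contracts to a smooth point. Perform the inverse blow-ups starting from a point of a $0$-curve, with all later centres off that curve. The $0$-curve becomes one more leaf, of multiplicity $1$. This gives a marking whose lattice is that of $\Theta$ with a summand $\Z F$ added. It represents $p\nu\in\langle E_i\rangle$. If we give $F$ a large area $T$, all inequalities \eqref{eq:horn} hold. Proposition \ref{prop:one}, for the weights $\mu_i/T$, and (S2) give the conditions of Theorem \ref{thm:add}.

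\subsubsection{Sufficiency}
Assume the conditions of Theorem \ref{thm:mult}, and set aside the indices with $d_i=0$. By (S1), there is a stable exceptional bundle of class $(p,c)$. Proposition \ref{prop:two} gives a marking, of the chain of type $(p,\pm q)$, which represents $c$ and satisfies \eqref{eq:horn}.

Realise this marking as a fibre of a blow-up $Y$ of a complex ruled surface of genus $g$. Blow up one further fibre for each index set aside, and extend $V$ accordingly. Choose a class $w\in D^\perp\subset H^2(Y;\R)$ which agrees with $\omega$ on $V$. Adding a multiple of $F$, we arrange that $w^2=[\omega]^2$. Let $u$ be the combination of the $D_j$ with $u\cdot D_j=1$ for all $j$. For small $\varepsilon>0$, the class $w+\varepsilon u$ has positive square and is positive on all components of all fibres. It is then positive on all exceptional classes, since these are sums of such components. By (R2) and (R3), it contains a symplectic form for which there is a symplectic Wahl chain in the classes $D_j$.

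Blow this chain down rationally. By Lemmas \ref{lem:ruled} and \ref{lem:lattice}, the result $X'$ is a blown-up ruled surface of genus $g$ with symplectic class $w$. Its fibre class is $F$, the $E_i$ are orthogonal exceptional classes, and it contains a $(p,q)$-pinwheel in the class $\pm c$.

It remains to match the type of the sphere bundle. The complement $\langle E_i\rangle^\perp\subset H_2(X')$ is spanned by $F$ and a class $\sigma+v$. Here $\sigma$ is a section of the ruled surface that we blew up to get $Y$, and $v$ is a rational combination of fibre components which does not depend on that surface. Changing the parity of $\sigma^2$ changes the parity of $(\sigma+v)^2$, so both types occur. With the right choice, (R2) identifies $X'$ with $X$. This proves Theorem \ref{thm:mult}.

Now assume the conditions of Theorem \ref{thm:add}. We may suppose that all $d_i$ are positive, since additional balls can be placed far away. By (S2) and Proposition \ref{prop:two}, one marking satisfies \eqref{eq:horn} for $\omega(E_i)=\mu_i$ and $\omega(F)=T$, for all large $T$. Let $\kappa_a$ be the coefficient of $F$ in $C_a$. It is an integer, because $C_a\in V+\Z\nu$ and $\nu$ is a combination of the $E_i$. Letting $T\to\infty$ gives $\kappa_a\ge0$, and \eqref{eq:fibre} gives $\sum m_a\kappa_a=1$. So exactly one leaf has $\kappa_a\ne0$, and this leaf has multiplicity $1$. The other $C_a$ span $\langle E_i\rangle\otimes\Q$.

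A fibre can be contracted onto any component of multiplicity $1$. Hence $D$ and the other leaves form the exceptional locus of an iterated blow-up of a point. Perform these blow-ups at a point of $\C P^2$, and let $H$ be a line missing that point. With $u$ as before, the class $tH-\sum\mu_iE_i+\varepsilon u$ is positive on all components of the exceptional locus when $\varepsilon$ is small. It is therefore K\"ahler for large $t$.

Blow down $D$ rationally, away from $H$. The resulting manifold contains a symplectic $(+1)$-sphere $H$, and $H^\perp=\langle E_i\rangle$ by Lemma \ref{lem:lattice}. By McDuff's theorem \cite{Mc1}, the complement of $H$ is a blow-up of a ball. Its exceptional classes are the $E_i$, since these are the only classes of $H^\perp$ with square $-1$ which pair to $-1$ with $K$. It contains a $(p,q)$-pinwheel in the class $\pm\sum d_iE_i$. Blow-ups of $\C^2$ with the same sizes are symplectomorphic, preserving the classes $E_i$ \cite{Mc2}. This proves Theorem \ref{thm:add}. Rescaling the blown-up ball and placing it in a Darboux chart of $M$ completes the proof of Theorem \ref{thm:asph}. \qed

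\end{document}
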